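\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=2.0cm,bottom=2.0cm,left=3.0cm,right=3.0cm,includehead,includefoot]{geometry}

\newenvironment{prf}{\noindent {\it Proof} \ }{\hfill $\Box$}
\newcommand{\p}{\partial}
\newcommand{\lm}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem*{thm}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{conj}{Conjecture}

\begin{document}

\title{The Zero Dispersion Limit of the Integrable Hierarchies\\ of Topological Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Lax--Levermore theory of soliton ensembles to the Dubrovin--Zhang hierarchy of an arbitrary real semisimple Frobenius manifold. The zero dispersion limit exists for all times and is given by a concave maximization problem built from periods. Until the gradient catastrophe it coincides with the solution of the principal hierarchy. For the constrained KP hierarchies no smallness of the initial data is needed.
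\end{abstract}

\parskip 1ex

\section{Introduction}

Up to Miura type transformations, a semisimple bihamiltonian structure with hydrodynamic limit is determined by this limit and by its central invariants \cite{DLZ}. If the limit comes from a Frobenius manifold, the value $\frac1{24}$ of the central invariants singles out the topological deformation of the principal hierarchy, also called the Dubrovin--Zhang hierarchy \cite{DZ,LWZ}. Liu, Zhang and Zhou \cite{LZZ} found this value for the constrained KP hierarchies. Their conjecture that the associated partition function is a tau function of these hierarchies was proved in \cite{CLPS}, and further lattice examples are treated in \cite{LQW}.

These results concern formal series in the dispersion parameter $\ep$. Such series describe a solution only until the solution of the principal hierarchy reaches a gradient catastrophe, and Dubrovin's universality conjecture \cite{Du3} concerns a shrinking neighbourhood of that point. It is natural to ask what the limit $\ep\to0$ is at all later times. For the KdV equation the answer was found by Lax and Levermore \cite{LL}. They replaced the initial datum by an ensemble of $O(1/\ep)$ solitons, and expressed the weak limit of the resulting solutions through an extremal problem with logarithmic kernel. Their method was extended to periodic data \cite{Ve}, to the defocusing NLS hierarchy \cite{JLM}, to the Toda lattice \cite{DM} and to the odd flows of the focusing Zakharov--Shabat hierarchy \cite{EJLM}. All these works rest on the spectral theory of a second order or $2\times2$ Lax operator. Soliton ensembles for a $3\times 3$ problem were constructed in \cite{BJM}. We do not know of an earlier Lax--Levermore theory for the constrained KP hierarchies of arbitrary order, or for a general Frobenius manifold.

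In this paper we develop such a theory, using only the Frobenius manifold. Let $t^a$ be the times of the hierarchy, one of which is $x$, and let $\theta_a$ and $\Omega_{ab}$ be the conserved densities and the two-point functions of the principal hierarchy. We work in a box $B$ of canonical coordinates with opposite vertices $u^0,u^1$. The box must be \emph{admissible}, a positivity condition that holds for all sufficiently small boxes. The solitons on the background $u^0$ are labelled by the points $\zeta$ of a union $\cS$ of intervals. The periods of the Frobenius manifold define their frequencies $\om_a(\zeta)$, their phases $\xi(\zeta;t)=\sum_a t^a\om_a(\zeta)$ and an interaction kernel $W(\zeta,\zeta')$. They also assign to an initial datum a \emph{scattering measure} $\nu$ on $\cS\times\R$. Discretizing $\nu$ gives a \emph{soliton ensemble}, which is a family of positive functions $\tau_\ep(t)$. All these objects are defined in Sec.\,\ref{sec-2} and Sec.\,\ref{sec-3}.

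\begin{thm}
Let $B$ be an admissible box in a real semisimple Frobenius manifold, and let $u:\R\to B$ be a measurable map equal to $u^0$ outside a bounded interval. Let $\nu$ be its scattering measure and $\tau_\ep$ any soliton ensemble for $\nu$. Then the following statements hold.
\begin{enumerate}
\item[(i)] Each $\tau_\ep$ is a tau function of the Dubrovin--Zhang hierarchy, in the sense of Proposition \ref{prop-sol}.
\item[(ii)] As $\ep\to0$, the function $\ep^2\log\tau_\ep$ converges together with its first derivatives, locally uniformly in any finite set of times, to
\begin{equation}\label{F}
F(t)=\max_{0\le\rho\le\nu}\Big\{\int\big(\xi(\zeta;t)-\gamma\big)\,d\rho(\zeta,\gamma)-\frac12\iint W(\zeta,\zeta')\,d\rho\,d\rho\Big\}.
\end{equation}
The gradient of $F$ is Lipschitz, and $0\le(\p_a\p_bF)\le(\Omega_{ab}(u^1))$ as quadratic forms. Hence at every time the conserved densities $\ep^2\p_x\p_a\log\tau_\ep$ converge, as distributions in $x$, to the bounded functions $\p_x\p_aF$.
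\item[(iii)] When all times other than $x$ vanish, $\p_x\p_aF=\theta_a(u(x))$. If $u(x)$ is the initial value of a $C^1$ solution $u(x,T)\in B$, $0\le T\le T_1$, of a flow $\p_T=\sum c^a\p_a$ of the principal hierarchy, then $\p_x\p_aF(x+Tc)=\theta_a(u(x,T))$.
\item[(iv)] If $\nu\{\xi(\zeta;t)=0\}=0$, then $(\p_aF)(Tt)\to\int_{\xi(\zeta;t)>0}\om_a\,d\nu$ as $T\to+\infty$.
\end{enumerate}
\end{thm}

Thus \eqref{F} continues the solution of the whole principal hierarchy through all its catastrophes. By (iv), the continuation eventually spreads into a train of solitons. The initial datum need not be smooth or have a single hump.

A general Dubrovin--Zhang hierarchy is an infinite series in $\ep$. In that case (i) means that the expansion of $\tau_\ep$ in the amplitudes of the solitons satisfies the equations to all orders. For the Drinfeld--Sokolov hierarchies of ADE type and for the constrained KP hierarchies, the $\tau_\ep$ give classical solutions of partial differential equations. In a suitable real form of the latter, every box is admissible.

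The passage from soliton sums to an extremal problem follows \cite{LL}. The soliton formula uses Givental's operator formalism and his phase form \cite{G1,G2}, together with a variant of the deformation argument of \cite{BPS}. The main new step is Lemma \ref{lem-th}, an analogue of the Thouless formula valid for every semisimple Frobenius manifold. With the representation of $W$ as a Gram matrix, it replaces both the WKB analysis of a Lax operator and the explicit solution of an equilibrium problem.

Sec.\,\ref{sec-2} introduces the hierarchies and constructs their multi-soliton solutions. Sec.\,\ref{sec-3} defines the scattering measure, and Sec.\,\ref{sec-4} proves the Main Theorem. The constrained KP hierarchies are treated in Sec.\,\ref{sec-5}, and the last section lists what remains open.

\section{The hierarchies and their multi-soliton solutions}\label{sec-2}

Let $M$ be a real analytic Frobenius manifold of dimension $n$, with metric $\eta$, connection $\nabla$, product $\circ$ and unit $e$. We assume that near a point $u^0$ it has real and pairwise distinct canonical coordinates $u_1,\dots,u_n$. The fields $f_i=\p/\p u_i$ are the idempotents, and $\eta=\sum\eta_i\,du_i^2$. For vector fields $Y=\sum Y^if_i$ and $Z=\sum Z^if_i$ we write
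\[ Y\diamond Z=\sum_i\eta_iY^iZ^i\,du_i \]
for the 1-form dual to $Y\circ Z$. Put $\sigma_i=\operatorname{sign}\eta_i$ and $y_i=\sigma_i(u_i-u_i^0)$. A \emph{box} is a set $B=\{0\le y_i\le h_i\}$ contained in the canonical chart, such that the ranges $J_i$ of the functions $u_i$ on $B$ are pairwise disjoint. Its vertex $y=(h_1,\dots,h_n)$ is denoted by $u^1$. No assumption is made on the signs $\sigma_i$.

Let $e_1=e,e_2,\dots,e_n$ be a basis of flat vector fields. For $a=(\alpha,m)$ with $m\ge0$ define vector fields $X_a$ by
\[ X_{\alpha,0}=e_\alpha,\qquad \nabla_YX_{\alpha,m}=Y\circ X_{\alpha,m-1},\quad X_{\alpha,m}(u^0)=0\quad(m\ge1). \]
The principal hierarchy is $\p_au_i=X_a^i\,\p_xu_i$, where $\p_a=\p/\p t^a$ and $x=t^{1,0}$. Other calibrations give linear combinations of the same flows. Define $\Omega_{ab}$ by $d\Omega_{ab}=X_a\diamond X_b$ and $\Omega_{ab}(u^0)=0$, and put $\theta_a=\Omega_{(1,0),a}$. The functions $\theta_{\alpha,0}$ are flat coordinates on $M$.

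We recall the topological deformation in the form given by Givental \cite{G1}. Put $\bar f_i=f_i/\sqrt{\eta_i}$. There is a unique homogeneous series $R(z)=1+R_1z+\cdots$ of endomorphisms of $TM$ such that $S_i(z)=R(z)\bar f_i\,e^{u_i/z}$ satisfies $z\nabla_YS_i=Y\circ S_i$. Its coefficients are real, and $R(z)R^*(-z)=1$. Define $V_{kl}$ by
\[ \sum_{k,l\ge0}(-z)^k(-z')^lV_{kl}=\frac{R^*(z)R(z')-1}{z+z'} . \]
At $u^0$ we use $\eta$ to regard the $V_{kl}$ as a symmetric tensor $V^{ab}$, and we sum over its indices. Write $t=\sum t^{\alpha,m}e_\alpha z^m=\sum t^i_mf_iz^m$. Let $Z_0$ be the product over $i$ of the Witten--Kontsevich tau functions in the times $t^i_m$, with $\ep^2$ replaced by $\ep^2/\eta_i$. The partition function at $u^0$ is
\begin{equation}\label{Z}
Z(t)=\Big(e^{\frac{\ep^2}2V^{ab}\p_a\p_b}Z_0\Big)\big(R^{-1}(t-ze)+ze\big).
\end{equation}
By \cite{DZ,BPS} there are unique power series $\Omega^\ep_{ab}$ in the variables $\ep^k\p_x^kw_\alpha$ such that $\tau=Z$ satisfies
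\begin{equation}\label{DZ}
\ep^2\p_a\p_b\log\tau=\Omega^\ep_{ab}(w,\ep w_x,\ep^2w_{xx},\dots),\qquad w_\alpha=\ep^2\p_x\p_{\alpha,0}\log\tau .
\end{equation}
They reduce to $\Omega_{ab}$ at $\ep=0$. The equations \eqref{DZ} form the Dubrovin--Zhang hierarchy, and their solutions are its tau functions.

Let $\cS$ be the disjoint union of the intervals $[0,h_i]$. A point $\zeta=(i,s)\in\cS$ stands for the value $\lm=u_i^0+\sigma_is\in J_i$ of the spectral parameter. The periods are the vector fields
\begin{equation}\label{I}
I^{(k)}(\zeta;u)=\sum_{m\ge0}(-1)^mR_m\bar f_i\;\p_\lm^{k-m}\varphi_i,\qquad \varphi_i=\sqrt{\frac2{\lm-u_i}},\quad k\in\mathbb Z,
\end{equation}
where $\p_\lm^{-1}$ is integration from $u_i$. These series converge near $\lm=u_i$. Their sums satisfy a Fuchsian system in $\lm$ whose finite singular points are $u_1,\dots,u_n$, and also
\begin{equation}\label{Ieq}
\p_\lm I^{(k)}=I^{(k+1)},\qquad \nabla_YI^{(k)}=-Y\circ I^{(k+1)};
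\end{equation}
see \cite{Du2,G2}. Put $\varrho=\sqrt{\eta_i(\lm-u_i)}=\sqrt{|\eta_i|(s-y_i)}$, with $\varrho>0$ for $s>y_i$ and $\im\varrho>0$ for $s<y_i$. As the $J_i$ are disjoint, $\varrho I^{(0)}$ is real analytic on $J_i\times B$. It equals $\sqrt2f_i$ at $\lm=u_i$.

Define the frequencies and the wave number by
\[ \om_{\alpha,m}(\zeta;u)=\sum_{k=0}^m\eta\big(I^{(-k-1)},X_{\alpha,m-k}\big),\qquad \kappa=\om_{1,0}. \]
We omit the argument $u$ when $u=u^0$. By \eqref{Ieq} the differential of this sum telescopes, and we have
\begin{equation}\label{om}
d\om_a=-I^{(0)}\diamond X_a,\qquad \om_a=2\sqrt2\,\varrho\,\big(X_a^i+O(s-y_i)\big),
\end{equation}
where $\om_a/\varrho$ is real analytic. In particular $\p_a\kappa=\p_x\om_a$ on solutions of the principal hierarchy, wherever $s\ne y_i$. Let $\Phi(\zeta;u)$ be equal to $I^{(0)}(\zeta;u)$ if $s>y_i$, and to zero otherwise.

A \emph{staircase} is a path $\Gamma$ from $u^0$ to $u^1$ consisting of finitely many segments, along each of which exactly one $y_k$ increases. On such a segment $Y\diamond Z=|\eta_k|Y^kZ^kdy_k$. So $(Y,Z)_\Gamma=\int_\Gamma Y\diamond Z$ is the scalar product of an $L^2$ space $\mathcal H_\Gamma$ of functions on $\Gamma$, whatever the signature of $\eta$. From \eqref{om} and the definition of $\Omega_{ab}$ we get
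\begin{equation}\label{gram}
(\Phi(\zeta),X_a)_\Gamma=\om_a(\zeta),\qquad (X_a,X_b)_\Gamma=\Omega_{ab}(u^1).
\end{equation}
For distinct points $\zeta=(i,s)$ and $\zeta'=(j,s')$ we define
\begin{equation}\label{W}
W(\zeta,\zeta')=\big(\Phi(\zeta),\Phi(\zeta')\big)_\Gamma .
\end{equation}
The corresponding objects for $n$ uncoupled KdV hierarchies are
\[ \om^0_{\alpha,m}(\zeta)=\eta(\bar f_i,e_\alpha)\,\p_\lm^{-m-1}\varphi_i\big|_{u^0},\qquad W^0(\zeta,\zeta')=2\delta_{ij}\log\frac{\sqrt s+\sqrt{s'}}{|\sqrt s-\sqrt{s'}|}. \]

\begin{lemma}\label{lem-W}
The integral \eqref{W} converges absolutely, with the bound $C(1+\delta_{ij}|\log|s-s'||)$, and does not depend on $\Gamma$. It is continuous for $\zeta\ne\zeta'$, and analytic there if $s,s'>0$. For small $s,s'$ it is given by the convergent series
\begin{equation}\label{WV}
W(\zeta,\zeta')=W^0(\zeta,\zeta')-V^{ab}\om^0_a(\zeta)\,\om^0_b(\zeta').
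\end{equation}
\end{lemma}

\begin{prf}
The component $\Phi^k(\zeta;u)$ is $O(\varrho^{-1})$ for $k=i$ and $O(\varrho)$ for $k\neq i$. This gives the bound. We may assume that $i\ne j$ or $s<s'$.

On the region $y_i<s$, $y_j<s'$ the form $\varpi=I^{(0)}(\zeta)\diamond I^{(0)}(\zeta')$ is closed. Indeed, $\nabla\varpi$ is symmetric by \eqref{Ieq} and the symmetry of the covariant derivative of the product. Use $\sqrt{s-y_i}$ as a coordinate in place of $y_i$ and, if $i\neq j$, $\sqrt{s'-y_j}$ in place of $y_j$. Then $\varpi$ is analytic up to the faces where these coordinates vanish, and its restrictions to the faces are zero. The union of the faces is connected, so $\varpi$ has a primitive that vanishes on it. Hence \eqref{W} is independent of $\Gamma$. Taking $\Gamma$ to begin with the whole $i$-th edge of $B$, we see that $W$ is the integral of $\varpi$ over the part $0\le y_i\le s$ of this edge. The substitution $y_i=s(1-r^2)$ now gives continuity and analyticity.

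Let $\mathcal V(u)$ be the result of applying
\[ \frac{\eta\big(R(z)\bar f_i,R(z')\bar f_j\big)-\delta_{ij}}{z+z'},\qquad z=-\p_\lm^{-1},\quad z'=-\p_{\lm'}^{-1}, \]
to $\p_\lm^{-1}\varphi_i(\lm)\,\p_{\lm'}^{-1}\varphi_j(\lm')$. Then $\mathcal V(u^0)=V^{ab}\om^0_a(\zeta)\om^0_b(\zeta')$. The convergence of \eqref{I} gives $\|R_m\|\le C^{m+1}m!$, hence $\|V_{kl}\|\le C_1^{k+l+1}k!\,l!$. So $\mathcal V$ converges for small $s,s'$ and $u$ near $u^0$, and it vanishes at $y_i=s$. From
\[ d\,\eta\big(S_i(z),S_j(z')\big)=\Big(\frac1z+\frac1{z'}\Big)S_i(z)\diamond S_j(z'),\qquad d\varphi_i=z^{-1}\varphi_i\,du_i \]
we obtain $d\mathcal V=\varpi-\delta_{ij}\varphi_i(\lm)\varphi_i(\lm')\,du_i$. Integrating over $0\le y_i\le s$ gives \eqref{WV}.
\end{prf}

Given distinct points $\zeta_j=(i_j,s_j)$ with $s_j>0$ and real numbers $\gamma_j$, $j=1,\dots,N$, put
\begin{equation}\label{tau}
\tau=\sum_{K\subset\{1,\dots,N\}}\ \prod_{j\in K}q_j\prod_{j,k\in K,\ j<k}e^{-W(\zeta_j,\zeta_k)},\qquad q_j=e^{(\xi(\zeta_j;t)-\gamma_j)/\ep}.
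\end{equation}
To substitute this into \eqref{DZ}, write $s_j=\delta^2k_j^2$ with $k_j>0$, and treat the $q_j$ as independent variables. By \eqref{WV}, $\tau$ is analytic in $\delta$ near zero. We have $\ep\p_aq_j=\om_a(\zeta_j)q_j$ and $\om_{\alpha,m}(\zeta_j)=O(\delta^{2m+1})$. So $\ep^k\p_x^kw_\alpha=O(\delta^{k+2})$, and both sides of \eqref{DZ} are well defined power series in $\delta$.

\begin{prop}\label{prop-sol}
The function \eqref{tau} satisfies \eqref{DZ} to all orders in $\delta$. If $\Omega^\ep_{ab}$ is a polynomial, then the corresponding equation holds in the classical sense, for all values of the $\zeta_j$, $\gamma_j$ and $t$.
\end{prop}

\begin{prf}
Give $D_a=\ep\p_a$, $a=(\alpha,m)$, the weight $2m+1$. For a function $G$ and a list $A=(a_1,\dots,a_k)$ put $G_A=D_{a_1}\cdots D_{a_k}G$. Let $\mathcal B$ be the algebra of power series in the symbols $G_A$ with $k\ge2$, completed by weight. Let $\mathcal A$ be its closed subalgebra generated by the $\ep^k\p_x^kw_\alpha$, where $w_\alpha=G_{(1,0),(\alpha,0)}$. The $n$ uncoupled KdV hierarchies express each $G_A$ as an element of $\mathcal A$ of the same weight. This defines a graded retraction $\mathcal B\to\mathcal A$ with a kernel $\mathcal I_0$, so that $\mathcal B=\mathcal I_0\oplus\mathcal A$.

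Suppose that $\tau_0$ is a tau function of the uncoupled hierarchies, and let
\[ G=\log\big(e^{\frac\vartheta2V^{ab}D_aD_b}\tau_0\big),\qquad\text{so that}\qquad \p_\vartheta G=\tfrac12V^{ab}(G_aG_b+G_{ab}). \]
Differentiating this equation gives
\[ (\p_\vartheta-V^{ab}G_aD_b)\,G_A=\tfrac12V^{ab}\Big(G_{abA}+\sum G_{aA'}G_{bA''}\Big), \]
where the sum runs over the splittings of $A$ into two nonempty lists. The right hand side defines a derivation $\Delta$ of $\mathcal B$ that raises weights. For $P\in\mathcal B$, the value of $e^{-\vartheta\Delta}P$ on $G$ is annihilated by $\p_\vartheta-V^{ab}G_aD_b$. If $P\in\mathcal I_0$, this value vanishes at $\vartheta=0$, hence to all orders in $\vartheta$.

Now put $\vartheta=1$ and substitute $R^{-1}t+\mathrm{const}$ for $t$. This substitution changes each $D_a$ by terms of higher weight. So the logarithm of the resulting function annihilates an ideal $\mathcal I=U\mathcal I_0$, where $U$ is an automorphism of $\mathcal B$ that differs from the identity by terms of higher weight. The ideal $\mathcal I$ does not depend on $\tau_0$ or on the constant, and $\mathcal B=\mathcal I\oplus\mathcal A$. Let $P_{ab}\in\mathcal A$ be determined by $G_{ab}-P_{ab}\in\mathcal I$. We apply this to two choices of $\tau_0$.

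First take $\tau_0=Z_0$, and give $\ep$ the weight $3$ and $t^{\alpha,m}$ the weight $2-2m$. This agrees with the weight of $D_a$, and all monomials of $\log Z_0$ have weight zero. Hence $G_A$ contains only monomials whose weight is at least that of $A$, and all the sums above converge coefficientwise. The same is true of the translation in \eqref{Z}, which involves only times of negative weight. Thus $Z$ satisfies $\ep^2\p_a\p_b\log Z=P_{ab}$, and $P_{ab}=\Omega^\ep_{ab}$ by uniqueness.

Next take for $\tau_0$ the sum \eqref{tau} formed with $\om^0$ and $W^0$. It is a product of the usual multi-soliton tau functions of the KdV hierarchies \cite{Di}. Here $D_a$ is of order $\delta^{2m+1}$, so all the sums converge as series in $\delta$. The operator $e^{\frac12V^{ab}D_aD_b}$ multiplies the term with index $K$ by
\[ \exp\Big(\tfrac12\sum_{j,k\in K}V^{ab}\om^0_a(\zeta_j)\om^0_b(\zeta_k)\Big). \]
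The factors with $j=k$ rescale the $q_j$, and by \eqref{WV} the others change $W^0$ into $W$. Since $R^{-1}(z)=R^*(-z)$, formula \eqref{I} shows that the substitution $t\mapsto R^{-1}t$ changes $\om^0$ into $\om$. We obtain \eqref{tau}, which therefore satisfies \eqref{DZ}.

If $\Omega^\ep_{ab}$ is a polynomial, both sides of \eqref{DZ} converge for small $\delta$. They are analytic in the $s_j$ on each connected set defined by an ordering of the $\zeta_j$, so they agree everywhere.
\end{prf}

All the $\Omega^\ep_{ab}$ are polynomials for the Frobenius manifolds of type ADE, whose hierarchies are those of Drinfeld and Sokolov \cite{FJR}.

\section{Definition of the scattering measure}\label{sec-3}

For $s<y_i$ the function $\om_a$ is purely imaginary. We put
\begin{equation}\label{N}
\cN_a(\zeta;u)=-\frac1{2\pi}\p_s\im\om_a=\frac{|\eta_i|}{\sqrt2\,\pi|\varrho|}\big(X_a^i+O(y_i-s)\big),\qquad s<y_i,
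\end{equation}
and $\cN_a=0$ for $s\ge y_i$. The function $\cN=\cN_{1,0}$ plays the role of the density of states of the constant solution $u$. We call the box $B$ \emph{admissible} if, for all $u\in B$ and $\zeta\in\cS$,
\[ \kappa(\zeta;u)>0\ \text{ when } s>y_i,\qquad \cN(\zeta;u)>0\ \text{ when } s<y_i . \]
Since $X^i_{1,0}=1$, formulae \eqref{om} and \eqref{N} show that all sufficiently small boxes are admissible.

\begin{lemma}\label{lem-th}
For every $u\in B$ and $\zeta\in\cS$ we have
\begin{align}
\int_\cS W(\zeta,\zeta')\,\cN_a(\zeta';u)\,d\zeta'&=\om_a(\zeta)-\re\om_a(\zeta;u),\label{th}\\
\int_\cS \om_b(\zeta')\,\cN_a(\zeta';u)\,d\zeta'&=\Omega_{ab}(u).\label{tr}
\end{align}
\end{lemma}

\begin{prf}
For $u,u'\in B$ and $k\in\mathbb Z$ define a linear map $T_k(u',u):T_uM\to T_{u'}M$ by
\[ T_k(u',u)\,Y=\sum_{j=1}^n\frac1{4\pi\sqrt{-1}}\oint I_j^{(0)}(\lm;u')\;\eta\big(I_j^{(-k)}(\lm;u),Y\big)\,d\lm . \]
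Here $I_j^{(k)}$ is the period attached to $u_j$, and the $j$-th contour closely surrounds $J_j$. The integrand is single valued on the contour. We fix its sign by requiring that the two square roots agree when $u'=u$.

At $u'=u$ the integrals are residues, and
\[ \res_{\lm=u_j}\big(\p_\lm^p\varphi_j\cdot\p_\lm^q\varphi_j\big)=2(-1)^p\delta_{p+q,0}. \]
By \eqref{I}, $T_k(u,u)$ is therefore the coefficient of $z^{-k}$ in $R(z)R^*(-z)$, that is, $T_k(u,u)=\delta_{k,0}$. Equation \eqref{Ieq} and an integration by parts give $\nabla_YT_k=Y\circ T_{k-1}$, where $\nabla$ and the product refer to the point $u'$. For $k<0$ it follows that all derivatives of $T_k$ vanish at $u'=u$, so $T_k=0$ by analyticity. Consequently
\begin{equation}\label{T}
X_{\alpha,m}(u')=\sum_{k=0}^mT_k(u',u)\,X_{\alpha,m-k}(u),
\end{equation}
because both sides satisfy the same recursion in $m$ and agree at $u'=u$.

The right hand side of \eqref{T} is the sum of the integrals
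\[ \frac1{4\pi\sqrt{-1}}\oint I_j^{(0)}(\lm;u')\,\p_\lm\om_a(\lm;u)\,d\lm,\qquad a=(\alpha,m). \]
Suppose that $y'_j\le y_j$ for all $j$. If $y'_j<y_j$, we shrink the $j$-th contour to the segment between $u'_j$ and $u_j$, and the integral becomes $\int\Phi(j,s;u')\,\cN_a(j,s;u)\,ds$. If $y_j'=y_j$, the integrand has a simple pole, and the integral is a multiple of $f_j$. So for every $k$ with $y'_k<y_k$ we have
\begin{equation}\label{abel}
\int_\cS\Phi^k(\zeta';u')\,\cN_a(\zeta';u)\,d\zeta'=X_a^k(u').
\end{equation}
If instead $y'_j\ge y_j$ for all $j$, the left hand side of \eqref{abel} is zero, since its two factors have disjoint supports.

Choose a staircase $\Gamma$ through $u$. We have shown that the function $\int\Phi(\zeta')\cN_a(\zeta';u)\,d\zeta'$ on $\Gamma$ equals $X_a$ on the part from $u^0$ to $u$, and vanishes on the rest. Pair it with $\Phi(\zeta)$ and with $X_b$. The bound in Lemma \ref{lem-W} allows us to change the order of integration. By \eqref{W} and \eqref{gram}, the left hand sides of \eqref{th} and \eqref{tr} equal $\int_{u^0}^u\Phi(\zeta)\diamond X_a$ and $\int_{u^0}^uX_b\diamond X_a$. By \eqref{om} and the definition of $\Omega_{ab}$, these are the right hand sides.
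\end{prf}

Let $B$ be admissible and let $u(x)$ be as in the Main Theorem. Define a measure $m$ and a function $\gamma$ on $\cS\times\R$ by
\begin{equation}\label{scat}
dm=\cN(\zeta;u(x))\,d\zeta\,dx,\qquad \gamma(\zeta,x)=x\kappa(\zeta)-\int_{-\infty}^x\big(\kappa(\zeta)-\re\kappa(\zeta;u(x'))\big)\,dx'.
\end{equation}
By admissibility, $m$ is nonnegative and $\gamma$ is nondecreasing in $x$. The \emph{scattering measure} $\nu$ of $u$ is the image of $m$ under the map $(\zeta,x)\mapsto(\zeta,\gamma(\zeta,x))$. It is finite and compactly supported. By \eqref{N} and Minkowski's inequality, its projection to $\cS$ has a density in $L^{3/2}$. Hence the bound of Lemma \ref{lem-W} is integrable with respect to $\nu\otimes\nu$.

For each $\ep>0$ take finitely many points $(\zeta_j,\gamma_j)$ in a fixed compact subset of $\cS\times\R$, with distinct $\zeta_j$ and $s_j>0$. Assume that the measures $\ep\sum_j\delta_{(\zeta_j,\gamma_j)}$ converge weakly to $\nu$, and that
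\begin{equation}\label{sep}
\lim_{r\to0}\ \limsup_{\ep\to0}\ \ep^2\sum_{i_j=i_k,\ 0<|s_j-s_k|<r}\big|\log|s_j-s_k|\big|=0 .
\end{equation}
The corresponding functions \eqref{tau} are called a \emph{soliton ensemble} for $\nu$. Ensembles exist. Indeed, if $\nu$ has mass $|\nu|>0$, take the first $\lfloor|\nu|/\ep\rfloor$ terms of a sequence of independent samples from $\nu/|\nu|$. Both conditions then hold almost surely, by the strong laws of large numbers for sums and for $U$-statistics.

\section{Proof of the Main Theorem}\label{sec-4}

Statement (i) is Proposition \ref{prop-sol}. We fix a finite set of times containing $x$, and put $X(t)=\sum t^aX_a$. Let $\mathcal E_t(\rho)$ be the expression in braces in \eqref{F}.

\noindent\emph{Step 1. Regularity of $F$.}
Fix a staircase $\Gamma$. For $0\le\rho\le\nu$ the function $\Phi\rho=\int\Phi(\zeta)\,d\rho$ belongs to $\mathcal H_\Gamma$, by Lemma \ref{lem-W} and Fubini's theorem. By \eqref{gram} and \eqref{W},
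\[ \mathcal E_t(\rho)=(\Phi\rho,X(t))_\Gamma-\int\gamma\,d\rho-\tfrac12\|\Phi\rho\|_\Gamma^2 . \]
So $\mathcal E_t$ is concave. As $W\in L^1(\nu\otimes\nu)$, it is weak-$*$ continuous in the density $d\rho/d\nu\in[0,1]$. Hence the maximum in \eqref{F} is attained.

Let $\rho$ and $\rho'$ be maximizers for $t$ and $t'$. The first order condition at $\rho$ reads
\[ (\Phi\rho'-\Phi\rho,\,X(t)-\Phi\rho)_\Gamma-\int\gamma\,d(\rho'-\rho)\le0 . \]
Adding the same condition at $\rho'$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{lip}
\|\Phi\rho-\Phi\rho'\|_\Gamma^2\le(\Phi\rho-\Phi\rho',X(t-t'))_\Gamma\le\|X(t-t')\|_\Gamma^2 .
\end{equation}
Thus $\Phi\rho$ is uniquely determined by $t$, and is a Lipschitz function of $t$. The function $F$ is a maximum of affine functions, and $(\Phi\rho,X_a)_\Gamma$ is a continuous selection of its subgradients. So $F$ is convex and of class $C^1$, and for any maximizer
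\begin{equation}\label{grad}
\p_aF(t)=(\Phi\rho,X_a)_\Gamma=\int\om_a\,d\rho .
\end{equation}
The bounds on the second derivatives follow from \eqref{lip} and \eqref{gram}.

\noindent\emph{Step 2. Convergence.}
For a set $K$ of solitons put $\rho_K=\ep\sum_{j\in K}\delta_{(\zeta_j,\gamma_j)}$. The sum \eqref{tau} has $2^{O(1/\ep)}$ terms, all positive. Therefore
\[ \ep^2\log\tau_\ep=\max_K\Big\{\int(\xi-\gamma)\,d\rho_K-\frac12\iint_{\zeta\ne\zeta'}W\,d\rho_K\,d\rho_K\Big\}+O(\ep). \]
Multiply $W$ by a continuous cutoff that vanishes near the diagonal and differs from $1$ only where $i=j$ and $|s-s'|<r$. By Lemma \ref{lem-W} and \eqref{sep}, this changes the above maximum by an amount that tends to zero as first $\ep\to0$ and then $r\to0$. It changes $F$ by an amount that tends to zero with $r$.

With the cutoff, the functional is continuous for weak convergence of measures. Every limit point of measures $\rho_K$ satisfies $0\le\rho\le\nu$. Conversely, every such $\rho$ is a limit of measures $\rho_K$. To see this, partition the compact set into small cells with $\nu$-null boundaries, and keep in each cell $C$ the proportion $\rho(C)/\nu(C)$ of the points. Hence $\ep^2\log\tau_\ep\to F$ pointwise.

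The functions $\log\tau_\ep$ are convex and $F$ is of class $C^1$. So the functions and their gradients converge locally uniformly \cite[Theorems 10.8 and 25.7]{Ro}. This proves (ii).

\noindent\emph{Step 3. The initial time.}
Let $x$ be the only nonzero time, so that $\xi=x\kappa(\zeta)$. The measures $0\le\rho\le\nu$ are exactly the images of the measures $\chi m$ with $0\le\chi\le1$. Let $\chi_*(\zeta,x')$ be the indicator function of the set $x'<x$. By \eqref{th} and \eqref{scat},
\[ \int W(\zeta,\cdot)\,\chi_*\,dm=\int_{-\infty}^x\big(\kappa(\zeta)-\re\kappa(\zeta;u(x'))\big)\,dx'=x\kappa(\zeta)-\gamma(\zeta,x). \]
So the variational derivative of $\mathcal E_t$ at $\chi_*$, evaluated at $(\zeta,x')$, equals
\[ x\kappa(\zeta)-\gamma(\zeta,x')-\int W(\zeta,\cdot)\,\chi_*\,dm=\gamma(\zeta,x)-\gamma(\zeta,x'). \]
This is nonnegative where $\chi_*=1$ and nonpositive where $\chi_*=0$. By concavity $\chi_*$ is a maximizer. Now \eqref{grad} and \eqref{tr} give
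\[ \p_aF=\int_{-\infty}^x\theta_a(u(x'))\,dx', \]
which is the first assertion of (iii).

\noindent\emph{Step 4. Classical solutions.}
Let $u(x,T)$ be as in (iii). The characteristic speeds are bounded on $B$, so $u=u^0$ for large $|x|$, uniformly in $T$. Let $\gamma_T$ and $\nu_T$ be the objects attached to $u(\cdot,T)$. Put $X=X(c)$, $\om_c=\sum c^a\om_a$ and $\cN_c=\sum c^a\cN_a$. We claim that $\nu_T$ is the image of $\nu$ under the shift $\gamma\mapsto\gamma-T\om_c(\zeta)$. If so, the function \eqref{F} attached to $u(\cdot,T)$ is $F(t+Tc)$, and Step 3 completes the proof of (iii).

Let $\psi$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and put $\psi_r=\psi(|s-y_i|/r)$. Suppose that $\p_TP=\p_xQ$ away from the set $s=y_i$. Since $\p_Ty_i=X^i\p_xy_i$, we have
\begin{equation}\label{cut}
\p_T(\psi_rP)-\p_x(\psi_rQ)=(X^iP-Q)\,\p_x\psi_r .
\end{equation}
Take first $P=\re\kappa$ and $Q=\re\om_c$. By \eqref{om} the right hand side of \eqref{cut} is $O(r^{1/2})$, so $\p_TP=\p_xQ$ holds in distributions. Hence the function $\tilde\gamma=\gamma_T(\zeta,x)+T\om_c(\zeta)$ satisfies
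\[ \p_x\tilde\gamma=\re\kappa(\zeta;u),\qquad \p_T\tilde\gamma=\re\om_c(\zeta;u). \]
For fixed $\zeta$ it is therefore locally constant on the open set $s<y_i(x,T)$.

Now let $H$ be a continuous function on $\cS\times\R$, and take $P=H(\zeta,\tilde\gamma)\cN$ and $Q=H(\zeta,\tilde\gamma)\cN_c$. These satisfy $\p_TP=\p_xQ$ away from $s=y_i$. By \eqref{N} the right hand side of \eqref{cut} is $O(r^{-1/2})$, and it is supported on a set of $s$ of length $O(r)$. Integrating over $\zeta$, $x$ and $T$ and letting $r\to0$, we find that $\iint H(\zeta,\tilde\gamma)\,\cN\,d\zeta\,dx$ does not depend on $T$. This is the claim.

\noindent\emph{Step 5. Large times.}
The terms of $\mathcal E_t(\rho)$ that do not contain $t$ are bounded uniformly in $\rho$. Hence
\[ T^{-1}F(Tt)\to\int\max\big(\xi(\zeta;t),0\big)\,d\nu . \]
If $\nu\{\xi(\zeta;t)=0\}=0$, the limit is differentiable at $t$, with derivatives $\int_{\xi>0}\om_a\,d\nu$. The gradients of convex functions converge at every point where their limit is differentiable \cite[Theorem 24.5]{Ro}. This proves (iv), and with it the Main Theorem.

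\section{The constrained KP hierarchies}\label{sec-5}

Consider the Lax equations
\begin{equation}\label{cKP}
\hbar\frac{\p L}{\p t_k}=\big[(L^{k/(r+1)})_+,L\big],\qquad L=D^{r+1}+v_rD^{r-1}+\dots+v_1+(D-\beta)^{-1}\mu,
\end{equation}
where $D=\hbar\p_x$ and $\hbar=\sqrt{-1}\,\ep$. For $r=0$ they contain the NLS equation, and for $r=1$ the Yajima--Oikawa system. Let $M$ be the set of real functions
\[ \Lambda(p)=p^{r+1}+v_rp^{r-1}+\dots+v_1+\frac{\mu}{p-\beta} \]
with $r+2$ distinct real critical points $z_i$. We use the Frobenius structure of \cite{Du1,LZZ}, with the sign of the metric reversed because $\hbar^2=-\ep^2$. Thus $u_i=\Lambda(z_i)$ and $\eta_i=-1/\Lambda''(z_i)$. The dispersionless limits of the flows \eqref{cKP} belong to the principal hierarchy \cite{LZZ}. Their characteristic speeds are $B_k'(z_i)$, where $B_k=(\Lambda^{k/(r+1)})_+$.

\begin{prop}
Every box in $M$ is admissible, and every function \eqref{tau} is the tau function of a solution of \eqref{cKP}. For any soliton ensemble the densities $\res L^{k/(r+1)}$ have weak limits at all times. Initially, and as long as the dispersionless solution is of class $C^1$, these limits are its densities $\res\Lambda^{k/(r+1)}$.
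\end{prop}

\begin{prf}
Let $p_\pm$ be the two roots of $\Lambda(p)=\lm$ that merge at $z_i$. The periods are given by differences of roots \cite{Du1}, and with our normalization $\kappa=(p_+-p_-)/\sqrt{-1}$. The roots can collide only at a critical value, and $u_i$ is the only critical value in $J_i$. So for $s>y_i$ they are complex conjugate, and $\kappa=2\im p_+>0$. For $s<y_i$ they are real, $\Lambda'$ has opposite signs at them, and
\[ 2\pi\cN=|\Lambda'(p_+)|^{-1}+|\Lambda'(p_-)|^{-1}>0. \]
Hence the box is admissible. The dispersionless equations $\p_{t_k}p=\p_xB_k(p)$ show that the frequency of the flow $t_k$ is $2\im B_k(p_+)$.

At fixed $\lm$ each root satisfies $\p p/\p u_k=\eta_k/(p-z_k)$. For roots $p,p'$ belonging to $\lm,\lm'$ this gives
\[ \frac{\p}{\p u_k}\log(p-p')=-\frac{\eta_k}{(p-z_k)(p'-z_k)}. \]
Together with \eqref{om}, this shows that $\log|(p_+-p'_+)/(p_+-\bar p'_+)|^2$ is a primitive of the form $\varpi$ from Lemma \ref{lem-W}. It vanishes when $p_+$ or $p'_+$ is real. Therefore
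\[ e^{-W(\zeta,\zeta')}=\Big|\frac{p_+-p'_+}{p_+-\bar p'_+}\Big|^2, \]
and \eqref{tau} is the KP multi-soliton tau function with parameters $(p_j,\bar p_j)$, where $p_j=p_+(\zeta_j)$.

Let $\Lambda_0$ be the function corresponding to $u^0$, with pole $\beta_0$. We recall the standard properties of the wave function of this KP solution \cite{Di}. It has the form
\[ \Psi=Ke^{\sum t_kB_k(p)/\hbar},\qquad K=1-\hbar(\log\tau)_xD^{-1}+\cdots, \]
with $B_k$ formed from $\Lambda_0$. It has simple poles at the $\bar p_j$, and satisfies conditions $\res_{\bar p_j}\Psi=C_j\Psi(p_j)$ with constant $C_j$. Any product of the same exponential with a rational function that has these poles and conditions, and a pole at infinity, is obtained from $\Psi$ by applying a differential operator. Consequently $L=K\Lambda_0(D)K^{-1}$ satisfies the Lax equations, and
\[ \res L^{k/(r+1)}=\res\Lambda_0^{k/(r+1)}-\ep^2\p_x\p_{t_k}\log\tau . \]
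Since $\Lambda_0(p_j)=\Lambda_0(\bar p_j)$, the function $(L-L_+)\Psi=\Lambda_0\Psi-L_+\Psi$ satisfies the same conditions. It has one additional simple pole, at $\beta_0$, with some residue $q(x,t)$. The operator $D-\beta$ with $\beta=\hbar q_x/q$ removes this pole, and the result must be a multiple $\mu\Psi$. So $L$ has the form \eqref{cKP}.

Finally, the derivative of $\res\Lambda^{k/(r+1)}$ with respect to $u_i$ is $-\eta_iB_k'(z_i)$. Hence the density $\theta$ of the flow $t_k$ equals $\res\Lambda_0^{k/(r+1)}-\res\Lambda^{k/(r+1)}$. The remaining statements now follow from the Main Theorem.
\end{prf}

\section{Conclusion}\label{sec-6}

For every real semisimple Frobenius manifold, formula \eqref{F} gives a continuation of the genus zero free energy to all times, and this continuation is the zero dispersion limit of multi-soliton solutions of the topological deformation. The concavity of the problem comes from the representation \eqref{W}. It holds for every signature of the metric, since the signs $\sigma_i$ only decide on which side of $u_i^0$ the solitons lie.

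The result has three limitations. First, as in \cite{LL}, the solutions considered are soliton ensembles, and we prove only that their initial values converge weakly to the given datum. Second, the finite sum \eqref{tau} comes from Givental's formula, so the proof does not cover unequal central invariants, such as those of the Drinfeld--Sokolov hierarchies of BCFG type. Third, we have not studied the local structure of the maximizer after the catastrophe. The case of the KdV equation \cite{LL} suggests the following statement, which we do not prove.

\begin{conj}
For generic piecewise analytic initial data, and $t$ in an open dense set, the set of $\zeta$ at which the projection of the maximizer to $\cS$ varies with $t$ is a finite union of intervals. The moving endpoints of these intervals are the Riemann invariants of a multi-phase Whitham system, which determines the second derivatives of $F$.
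\end{conj}

\end{document}
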